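\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sV}{\mathsf V}
\newcommand{\st}{\mathsf t}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
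\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Logarithmic Sobolev inequality and holonomy]{A necessary and sufficient condition for the logarithmic Sobolev inequality on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed Riemannian manifolds whose Brownian loop measure satisfies a logarithmic Sobolev inequality. They are the simply connected manifolds on which every average of the Jacobi operator, taken over an invariant measure of the geodesic frame flow on the holonomy bundle, has a positive eigenvalue. Sufficiency is proved by tensorization over time intervals, and necessity by constructing measures concentrated near projections of long horizontal curves. As a consequence, the inequality fails on all Ricci-flat manifolds, holds on K\"ahler manifolds of positive holomorphic sectional curvature, and can be destroyed by an arbitrarily small change of the metric.
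\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the logarithmic Sobolev inequality for the law of a Brownian loop on a closed Riemannian manifold $M$. This inequality yields hypercontractivity and a spectral gap for the Ornstein--Uhlenbeck semigroup constructed in \cite{DR}. For paths with a free endpoint it holds on every closed manifold, see \cite{AE,Hsu97,CHL}. Deciding when it holds for loops is a problem that goes back to Gross \cite{Gr91}.

Once the endpoint is pinned, the answer depends on $M$. The manifold must be simply connected, since indicators of homotopy classes have zero energy. Eberle \cite{Eb} showed that this is not enough, as a negatively curved neighborhood of a closed geodesic can destroy even the spectral gap. In the positive direction, the inequality is known with an additional potential \cite{Gr91,Aida96,GM}, with a modified Dirichlet form \cite{Aida00}, and for heat kernel measures on loop groups \cite{DL}. Aida \cite{Aida98} proved irreducibility for simply connected $M$. Chen, Li and Wu obtained a weak Poincar\'e inequality under positive Ricci curvature \cite{CLW11}, and a Poincar\'e inequality on hyperbolic space \cite{CLW10}. For recent semiclassical results we refer to \cite{Aida25}.

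Theorem~\ref{thm:main} solves the problem for all closed manifolds. We are not aware of an earlier condition that is both necessary and sufficient. The condition is dynamical and depends on the holonomy group. For the generic holonomy $\operatorname{SO}(n)$, it says that the Ricci curvature has positive mean under every invariant measure of the geodesic flow. Thus one closed geodesic with nonpositive total Ricci curvature is an obstruction, even when it is unstable, in contrast with the stable geodesics of \cite{Eb}. On K\"ahler manifolds such a geodesic need not be an obstruction.

Our argument bears some resemblance to the strategy of Baudoin, Gordina and Sarkar \cite{BGS}. They express a functional inequality through a transportation or entropy cost which adds up over the factors of a product, so that the constant does not see the number of factors. They then transfer the inequality along projections which are isometric on horizontal spaces. The loop measure is not a product and their theorems do not apply to it. In our setting the cost is the energy of F\"ollmer's drift \cite{Fo}, and the factors are time intervals accumulating at the pinned endpoint. On each of them we prove an estimate in the spirit of Myers' theorem and of \cite{LY}, working on the holonomy bundle, whose horizontal paths project isometrically to $M$. The last interval is handled by an argument related to the Clark--Ocone formulas of \cite{GM,Aida00}. For necessity we project a long horizontal curve to $M$ and make Brownian motion follow it by means of a drift with memory. The analysis of this process uses a corrector as in \cite{PSV} and the forward--backward decomposition of \cite{LZ}.

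Section~\ref{sec:main} contains the setting and the main theorem. Sufficiency and necessity are proved in Sections~\ref{sec:suff} and~\ref{sec:nec}, which can be read independently. In Section~\ref{sec:ex} we work out the criterion for several classes of manifolds.

\section{Loop measures and the holonomy bundle}\label{sec:main}

Let $M$ be a closed, connected, simply connected Riemannian manifold of dimension $n\ge2$. Fix $o\in M$ and let $p_t$ be the heat kernel of $\frac12\Delta$. We write $\gamma$ for the coordinate process, $(\cF_t)$ for its filtration, $\PP$ for the law of Brownian motion started at $o$, and $\mu$ for the law of the Brownian loop of duration $1$ based at $o$. Thus
\begin{equation}\label{eq:bridge}
\frac{d\mu}{d\PP}\Big|_{\cF_t}=\frac{p_{1-t}(\gamma_t,o)}{p_1(o,o)},\qquad t<1.
\end{equation}
Fix an orthonormal frame $u_0:\R^n\to T_oM$. Let $U_t$ be its Levi-Civita parallel transport along $\gamma$, and let $b_t=\int_0^tU_s^{-1}\circ d\gamma_s$. Under $\PP$ the process $b$ is a Brownian motion.

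Let $\HH$ be the Hilbert space of paths $h:[0,1]\to\R^n$ with $h_0=h_1=0$ and $|h|_\HH^2=\int_0^1|\dot h|^2dt<\infty$. For a smooth cylindrical function $F=f(\gamma_{t_1},\dots,\gamma_{t_l})$ with $t_j<1$, put
\[
D_hF=\sum_j\la U_{t_j}^{-1}\nabla_jf,h_{t_j}\ra,\qquad \cE(F)=\int|DF|_\HH^2\,d\mu,
\]
where $DF\in\HH$ represents $h\mapsto D_hF$. The form $\cE$ is closable \cite{DR,Dr94}, and $\mathcal D(\cE)$ denotes the domain of its closure. We write $\Ent(F^2)=\mu(F^2\log F^2)-\mu(F^2)\log\mu(F^2)$ and consider two inequalities, each required for all $F\in\mathcal D(\cE)$ with some constant $C$.
\begin{enumerate}
\item \emph{Logarithmic Sobolev inequality:}
\begin{equation}\label{LSI}\tag{LSI}
\Ent(F^2)\le C\,\cE(F).
\end{equation}
\item \emph{Defective logarithmic Sobolev inequality:}
\begin{equation}\label{DLSI}\tag{DLSI}
\Ent(F^2)\le C\,\cE(F)+C\mu(F^2).
\end{equation}
\end{enumerate}

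The \emph{holonomy bundle} $\cP$ is the set of frames obtained from $u_0$ by parallel transport along piecewise smooth curves. Since $M$ is closed and simply connected, $\cP$ is a compact manifold \cite[Chapters II and IV]{KN}. For $\xi\in\R^n$ let $H_\xi$ be the horizontal vector field on $\cP$ which projects to $u\xi$ at $u$. Its flow transports $u$ along the geodesic with initial velocity $u\xi$. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, we set
\[
R_u(\xi,\zeta)=u^{-1}R(u\xi,u\zeta)u,\qquad \Ric_u\xi=\sum_iR_u(\xi,e_i)e_i .
\]

\begin{definition}
Let $e\in\R^n$ be a unit vector, and let $\lambda$ be a probability measure on $\cP$ which is invariant under the flow of $H_e$. Put $\ov R=\int R_u\,\lambda(du)$. The symmetric operator $\cJ\zeta=\ov R(\zeta,e)e$ on $\R^n$ is called an \emph{averaged Jacobi operator} of $M$.
\end{definition}

\begin{theorem}\label{thm:main}
The following are equivalent.
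\begin{enumerate}
\item[(i)] The loop measure satisfies \eqref{LSI}.
\item[(ii)] The loop measure satisfies \eqref{DLSI}.
\item[(iii)] Every averaged Jacobi operator of $M$ has a positive eigenvalue.
\end{enumerate}
\end{theorem}

A change of $o$ or $u_0$ conjugates the averaged Jacobi operators. A change of duration amounts to rescaling the metric, which multiplies them by a positive number. This gives the following.

\begin{corollary}
The validity of \eqref{LSI} depends neither on the base point nor on the duration of the loop.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (i) implies (ii). As $M$ is simply connected, only constants have zero energy \cite{Aida98}. For an irreducible conservative Dirichlet form on a probability space, the defective inequality implies the tight one, see \cite{Mi} and \cite[Corollary 1.3]{Wa}. Hence (ii) implies (i). The equivalence of (ii) and (iii) is the content of Theorems~\ref{thm:suff} and~\ref{thm:nec}.
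\end{proof}

\subsection{Invariant measures and horizontal curves}
The next two lemmas put (iii) and its negation in the forms that we use. For a symmetric matrix $A$ define $\Ric^A_u$ by
\[
\la\Ric_u^A\xi,\xi'\ra=\tr\big(A\,R_u(\cdot,\xi)\xi'\big),
\]
so that $\Ric^{\Id}=\Ric$.

\begin{lemma}\label{lem:dual}
Assume \textup{(iii)}. There are $\kappa>0$ and finitely many pairs $(A,\psi)$, with $0\le A\le\Id$ and $\psi\in C^\infty(\cP)$, such that for every unit vector $e$ one of the pairs satisfies
\[
\la\Ric^A_ue,e\ra+H_e\psi(u)\ge\kappa\quad\text{for all }u\in\cP.
\]
\end{lemma}

\begin{proof}
Fix $e$ and let $\Phi_s$ be the flow of $H_e$. The corresponding operators $\cJ$ form a compact convex set disjoint from the cone of negative semidefinite matrices. By separation there is $0\le A\le\Id$ with $\tr(A\cJ)>0$ for all of them. So $f(u)=\la\Ric_u^Ae,e\ra$ has positive mean under every invariant probability measure.

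It follows that $f_\ell=\ell^{-1}\int_0^\ell f\circ\Phi_s\,ds$ is positive on $\cP$ for some $\ell$. Otherwise a weak limit of occupation measures of long orbits would be an invariant measure giving $f$ a nonpositive mean. Now $f_\ell=f+H_e\psi$ for $\psi=\int_0^\ell(1-s/\ell)f\circ\Phi_s\,ds$. The same pair works for unit vectors near $e$, and the sphere is compact.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $e,\lambda,\ov R$ be as in the definition. For each $r>0$ there is a smooth $\beta:[0,1]\to\R^n$ with $|\beta|\le1$ such that the solution of $\dot u_t=rH_{\beta_t}(u_t)$ started at $u_0$ satisfies, as $r\to\infty$,
\begin{equation}\label{eq:curve}
\int_0^1|\beta_t-e|^2dt\to0,\qquad \sup_{t\le1}\Big|\int_0^t(R_{u_s}-\ov R)\,ds\Big|\to0.
\end{equation}
\end{lemma}

\begin{proof}
The set of points joined to $u_0$ by a Lipschitz horizontal curve of length at most $j$ is compact. These sets cover $\cP$, so one of them contains a nonempty open set. Every point is steered into that open set by some control, and the same control works for nearby points. By compactness, any two points of $\cP$ are joined by a horizontal curve of length at most some $D_0$.

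Let $\eps>0$ and $\ell=D_0/\eps$. By invariance, $\ov R$ is the $\lambda$-mean of the averages of $R$ over orbit segments of $H_e$ of length $\ell$. So there are finitely many such segments, with repetitions allowed, over whose union the average of $R$ is within $\eps$ of $\ov R$. Join them into a closed curve through $u_0$ by arcs of length at most $D_0$, and run through it periodically at speed $r$. The upper limits of both quantities in \eqref{eq:curve} are then $O(\eps)$. For fixed $r$ the curve depends continuously on $\beta\in L^1$, so we may mollify $\beta$. Finally let $\eps\to0$ slowly as $r\to\infty$.
\end{proof}

\section{Tensorization over time intervals}\label{sec:suff}

In this section $C,c>0$ depend only on $M$ and may change from line to line.

\begin{theorem}\label{thm:suff}
Assume \textup{(iii)}. If $F>0$ is smooth and cylindrical, $\mu(F^2)=1$ and $F^2\le e^L$, then
\begin{equation}\label{eq:loglog}
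\Ent(F^2)\le C\,\cE(F)+C\log(2+L).
\end{equation}
Moreover, \eqref{DLSI} holds.
\end{theorem}

We use the following known facts. For $0<s\le1$, $d=d(z,o)$ and $j=1,2$,
\begin{equation}\label{eq:heat}
-\log p_s(z,o)\le C\Big(1+\frac{d^2}s\Big),\qquad|\nabla_z^j\log p_s(z,o)|\le C\Big(\frac1{\sqrt s}+\frac ds\Big)^j,
\end{equation}
see \cite{ST} and \cite[Chapter 5]{HsuBook}. By \cite{MS}, uniformly in a neighborhood of $o$,
\begin{equation}\label{eq:MS}
\lim_{s\to0}s\nabla^2\log p_s(\cdot,o)=-\tfrac12\nabla^2d(\cdot,o)^2 .
\end{equation}
Time reversal, \eqref{eq:bridge} and the exit time estimate for Brownian motion give
\begin{equation}\label{eq:exit}
\mu\Big(\sup_{t\ge1-s}d(\gamma_t,o)\ge x\Big)\le Ce^{-cx^2/s},\qquad x>0.
\end{equation}

Finally we recall integration by parts on path space \cite{Dr92,CM}, see also \cite[Chapter 8]{HsuBook}. Curvature is evaluated at $U_t$ unless a frame is indicated. Let $Z$ be a smooth cylindrical function of the path on $[0,T]$. Let $X=x+\int_0^T\la f,db\ra$, with $x$ constant and $f$ bounded and deterministic. If $h$ is adapted, $h_0=0$ and $\dot h$ is bounded, then
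\begin{equation}\label{eq:ibp}
\E_\PP[X\,D_hZ+Z\,D_hX]=\E_\PP\Big[ZX\int_0^T\la\dot h+\tfrac12\Ric h,db\ra\Big],
\end{equation}
where
\[
D_hX=\int_0^T\la f,(\dot h+\tfrac12\Ric h)\,dt-q\,db\ra,\qquad q_t=\int_0^tR(\circ\,db_s,h_s).
\]
This is the derivative at $\eps=0$ of Girsanov's formula for the process $\int e^{-\eps q}db+\eps\int(\dot h+\frac12\Ric h)dt$, whose development has derivative $Uh$.

\subsection{The drift of a tilted loop measure}
Fix $F$ as in Theorem~\ref{thm:suff}. Let $\nu=F^2\mu$, and let $\E$ and $\|\cdot\|_2$ refer to $\nu$. Let $g_t$ be the time derivative of $D\log F^2$, which is bounded. Put
\[
\sH=\Ent(F^2),\qquad \sI=\E\int_0^1|g|^2dt=4\cE(F),\qquad\eta_t=\E[g_t\mid\cF_t].
\]
If $T<1$ exceeds all the times on which $F$ depends, the density of $\nu$ with respect to $\PP$ on $\cF_T$ is the positive smooth cylindrical function $Z=F^2p_{1-T}(\gamma_T,o)/p_1(o,o)$. By Girsanov's theorem $db=dW+v\,dt$ on $[0,1)$, where $W$ is a $\nu$-Brownian motion and $v$ is adapted and bounded on each $[0,T]$.

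The drift corresponding to $\mu$ itself is $\hat v_t=U_t^{-1}\nabla\log p_{1-t}(\gamma_t,o)$. The difference $\alpha=v-\hat v$ vanishes near $t=1$. For every $t<1$, Girsanov's formula gives
\begin{equation}\label{eq:entropy}
\sH=\frac12\E\int_0^t|v|^2ds-\E\log\frac{p_{1-t}(\gamma_t,o)}{p_1(o,o)}+\frac12\E\int_t^1|\alpha|^2ds.
\end{equation}
In particular $\E\int_0^1|\alpha|^2ds=2\sH$. The entropy inequality and \eqref{eq:exit} give
\begin{equation}\label{eq:dist}
\E\,d(\gamma_t,o)^2\le C(1-t)(1+\sH).
\end{equation}
For an interval $J$ put $\sI_J=\E\int_J|g|^2dt$ and $\sV_J=\E\int_J|v|^2dt$. By \eqref{eq:heat} and \eqref{eq:dist} we have $\E|\hat v_t|^2\le C(1+\sH)/(1-t)$, and so
\begin{equation}\label{eq:crude}
\sV_J\le C(1+\sH)\quad\text{whenever }|J|\le4\operatorname{dist}(J,1).
\end{equation}

\begin{lemma}\label{lem:mart}
We have $v=\eta+w$ almost everywhere, where $w_t=m_t+\frac12\int_0^t\Ric v\,ds$ and $m$ is a continuous $\nu$-martingale on $[0,1)$, bounded on each $[0,T]$.
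\end{lemma}

\begin{proof}
There is a bounded random vector $x_T$ such that $D_h\log Z=\int_0^T\la\dot h,g+x_T\ra dt$ whenever $h_0=0$. Formula \eqref{eq:ibp} with $X=1$ reads
\[
\E\int_0^T\la\dot h_t,g_t+x_T\ra dt=\E\int_0^T\Big\la\dot h_t,v_t+\frac12\int_t^T\Ric v\,ds\Big\ra dt.
\]
Since $\dot h$ is an arbitrary bounded adapted process, the claim holds on $[0,T]$ with $m_t=\E[x_T-\frac12\int_0^T\Ric v\,ds\mid\cF_t]$. This martingale is continuous because the filtration is Brownian under an equivalent measure. It does not depend on $T$, since $v$ and $\eta$ do not.
\end{proof}

\subsection{The inequality on one interval}
The constants in the next lemma do not depend on the interval, which will allow us to add the estimates up. We write $[m]$ for the scalar quadratic variation of $m$.

\begin{lemma}\label{lem:block}
Let $J=[s,s+\ell]\subset[0,1)$ and $\phi(t)=\ell^{-1/2}\operatorname{dist}(t,\R\setminus J)$. Let $A$ be an $\cF_s$-measurable symmetric matrix with finitely many values and $0\le A\le\Id$. Then
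\begin{align}
\E\int\phi^2\,d[m]&\le C(1+\sI_J+\ell\,\sV_J),\label{eq:B1}\\
\E\int\phi^2\la\Ric^Av,v\ra\,dt&\le C(1+\sI_J+\ell^2\sV_J).\label{eq:B2}
\end{align}
\end{lemma}

\begin{proof}
Note that $\int\dot\phi^2=1$, $\phi^2\le\ell$ and $\int\phi^2=\ell^2/12$. Put $\mathcal B=1+\sI_J+\ell^2\sV_J$, $\Sigma=\E\int\phi^2d[m]$ and
\[
\Xi=\int\dot\phi\,db,\qquad \Psi=\frac12\int\phi\Ric db-\int\dot\phi\,g\,dt,\qquad Q_t=\int_s^t\phi\Ric^A\circ\,db.
\]
Then $dQ=\phi\Ric^A(dW+v\,dt)+\phi\,\vartheta\,dt$, where the It\^o correction satisfies $|\vartheta|\le C$. Hence
\[
\|\Psi\|_2^2+\sup_{t\in J}\|Q_t\|_2^2\le C\mathcal B .
\]
Let $E$ be an event on which $A$ takes a given value, and let $\zeta$ be a unit eigenvector of that value. Apply \eqref{eq:ibp} with $h=\mathbf 1_E\phi\zeta$ and $X=\la\zeta,\Xi\ra$. Multiply by the eigenvalue, and sum over an eigenbasis and over $E$. The result is
\begin{equation}\label{eq:second}
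\E\la A\Xi,\Xi+\Psi\ra=\E\Big[\tr A+\frac12\int\phi\dot\phi\tr(A\Ric)\,dt+\int\dot\phi\la Q,v\ra dt\Big].
\end{equation}
In the last term write $v=\eta+w$, and apply It\^o's formula to $\phi\la Q,w\ra$. By Lemma~\ref{lem:mart},
\begin{align*}
&\E\int\dot\phi\la Q,v\ra dt+\E\int\phi^2\la\Ric^Av,v\ra dt\\
&\quad=\E\int\Big(\dot\phi\la Q,\eta\ra+\phi^2\la\Ric^Av,\eta\ra-\phi^2\la\vartheta,w\ra-\frac\phi2\la Q,\Ric v\ra\Big)dt\\
&\qquad-\E\int\phi\sum_id[Q^i,m^i].
\end{align*}
By the Cauchy--Schwarz inequality, the first expectation on the right is at most $C\mathcal B$ in absolute value. By the Kunita--Watanabe inequality, the second is at most $C\ell\,\Sigma^{1/2}$. Thus \eqref{eq:second} yields
\begin{equation}\label{eq:B0}
\frac12\E\la A\Xi,\Xi\ra+\E\int\phi^2\la\Ric^Av,v\ra dt\le C\mathcal B+C\ell\,\Sigma^{1/2}.
\end{equation}
On the other hand,
\[
\Xi=\int\dot\phi\,dW+\int\dot\phi\,\eta\,dt-\frac12\int\phi\Ric v\,dt-\int\phi\,dm,
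\]
so $\Sigma\le2\E|\Xi|^2+C\mathcal B$. Together with \eqref{eq:B0} for $A=\Id$ this proves \eqref{eq:B1}. It follows that $\ell\,\Sigma^{1/2}\le1+\ell^2\Sigma\le C\mathcal B$, and \eqref{eq:B0} gives \eqref{eq:B2}.
\end{proof}

\subsection{Summation over intervals}

\begin{lemma}\label{lem:sum}
Assume \textup{(iii)} and let $1/\eps\ge4$ be an integer. For all $\tau\in(0,1)$,
\[
\E\int_0^{1-\tau}|v|^2dt\le C_\eps\Big(1+\sI+\log\frac1\tau\Big)+C\eps\sH,
\]
where $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
Put $\Theta(t)=\E|w_t|^2$. Then $d\Theta=d\,\E[m]+\E\la\Ric v,w\ra dt$, and $|\E\la\Ric v,w\ra|\le C(\Theta+\E|\eta|^2)$. For $t\le t'$, Gronwall's lemma gives
\begin{equation}\label{eq:gron}
\Theta(t)\le C(\Theta(t')+\sI),\qquad\Theta(t')\le C\big(\Theta(t)+\sI+\E|m_{t'}-m_t|^2\big).
\end{equation}

We first bound $\Theta$ at one time. Divide $[1-2\eps,1-\eps]$ into $1/\eps$ intervals of length $3\ell=\eps^2$. By \eqref{eq:crude} one of them, say $J'$, has $\sV_{J'}\le C\eps(1+\sH)$. Let $J=[s,s+\ell]$ be its middle third and $\xi=w_s$. From \eqref{eq:B1} on $J'$ we get $\ell\,\E|m_{s+\ell}-m_s|^2\le C(1+\sI+\ell\,\sV_{J'})$, whence
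\begin{equation}\label{eq:frozen}
\E\int_J|v-\xi|^2dt\le C(1+\sI+\ell\,\sV_{J'}).
\end{equation}
Let $(A,\psi)$ be the first pair in Lemma~\ref{lem:dual} which works for $\xi/|\xi|$, or any fixed pair if $\xi=0$. This choice is $\cF_s$-measurable, and
\[
\frac\kappa2|\xi|^2\le\la\Ric^Av,v\ra+|\xi|H_v\psi(U)+C|v-\xi|^2.
\]
Multiply by $\phi^2$, with $\phi$ associated with $J$, and integrate. It\^o's formula for $\phi^2\psi(U)$ shows that the middle term on the right contributes at most $C\ell\,\E|\xi|$. Using \eqref{eq:B2} and \eqref{eq:frozen} for the other two, we find
\[
\ell^2\Theta(s)\le C(1+\sI+\ell^2\sV_{J'})+C\ell\,\Theta(s)^{1/2}.
\]
Therefore
\begin{equation}\label{eq:onetime}
\Theta(s)\le C_\eps(1+\sI)+C\eps\sH .
\end{equation}
By \eqref{eq:gron} a bound of the same form holds on $[0,s]$.

For later times put $\ell_j=2^{-j}(1-s)$, $s_j=1-\ell_j$ and $\Delta_j=\E|m_{s_{j+1}}-m_{s_j}|^2$. Let $J_j$ be the interval of length $\ell_j$ concentric with $[s_j,s_{j+1}]$. By \eqref{eq:B1} and \eqref{eq:crude},
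\[
\ell_j\Delta_j\le C\big(1+\sI_{J_j}+\ell_j(1+\sH)\big).
\]
The intervals $J_j$ have bounded overlap, and $\sum_j\ell_j\le4\eps$. So for every $l\ge1$, \eqref{eq:gron} gives
\begin{align*}
\int_s^{s_l}\Theta\,dt&\le C\sum_{j<l}\ell_j\Big(\Theta(s)+\sI+\sum_{i\le j}\Delta_i\Big)\\
&\le C\Big(\Theta(s)+\sI+\sum_{i<l}\ell_i\Delta_i\Big)\le C\big(\Theta(s)+\sI+l+\eps\sH\big).
\end{align*}
Take $l=\lceil\log_2(1/\tau)\rceil$, and use \eqref{eq:onetime} and $v=\eta+w$.
\end{proof}

\begin{lemma}\label{lem:end}
There is $\tau_0\in(0,\frac12)$, independent of $F$, such that $\tau=\tau_0/(1+L)$ satisfies $\E\int_{1-\tau}^1|\alpha|^2dt\le4\sI+C$.
\end{lemma}

\begin{proof}
Let $\hat\sigma_t$ be the Hessian of $\log p_{1-t}(\cdot,o)$ in the frame $U_t$. The It\^o and Bochner formulas give $d\hat v=\hat\sigma(dW+\alpha\,dt)+\frac12\Ric\hat v\,dt$. Hence $z=w-\hat v=\alpha-\eta$ has drift $(\frac12\Ric-\hat\sigma)\alpha$. Write $(1-t)(\frac12\Ric-\hat\sigma)=\Id+B$. Near $t=1$ the process $z=-\eta$ is bounded, so It\^o's formula for $(1-t)|z|^2$ gives
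\[
\E\int_{1-\tau}^1\big(2\la\alpha+B\alpha,z\ra-|z|^2\big)dt\le0 .
\]
The integrand equals $|\alpha|^2-|\eta|^2+2\la B\alpha,\alpha-\eta\ra$. By \eqref{eq:heat} we always have $|B|\le C/(1-t)$. By \eqref{eq:MS}, if $x_0$ and $\tau_0$ are small, then $|B|\le\frac18$ when $t\ge1-\tau_0$ and $d(\gamma_t,o)<x_0$. Consequently
\begin{equation}\label{eq:bad}
\frac12\E\int_{1-\tau}^1|\alpha|^2dt\le2\sI+C\,\E\int_{1-\tau}^1\mathbf 1_{\{d(\gamma_t,o)\ge x_0\}}\frac{|\alpha|^2}{(1-t)^2}dt .
\end{equation}
For $s\le\tau$ let $\st$ be the first time in $[1-s,1]$ at which $d(\gamma,o)\ge x_0$, with $\st=1$ if there is none. Put $\rho_t=\mu(F^2\mid\cF_t)$. The $\mu$-submartingale $\rho_t\log(\rho_te^{-L})$ takes values in $[-e^L,0]$ and has compensator $\frac12\int\rho|\alpha|^2dt$. Optional stopping and \eqref{eq:exit} give
\[
\E\int_\st^1|\alpha|^2dt\le2e^L\mu(\st<1)\le Ce^{L-c/s}\le Ce^{-c/(2s)},
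\]
provided $\tau_0\le c/2$. Summing over $s=2^{-j}\tau$, we see that the last term of \eqref{eq:bad} is bounded by a constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:suff}}
Take $\tau$ from Lemma~\ref{lem:end} and put $\sV=\E\int_0^{1-\eps\tau}|v|^2dt$. It\^o's formula for an embedding of $M$ in Euclidean space gives $\E\,d(\gamma_{1-\tau},\gamma_{1-\eps\tau})^2\le C\tau(1+\sV)$. Together with \eqref{eq:dist} this yields
\[
\tau^{-1}\E\,d(\gamma_{1-\tau},o)^2\le C(1+\sV+\eps\sH).
\]
Now use \eqref{eq:entropy} at $t=1-\tau$, the first bound in \eqref{eq:heat}, and Lemmas~\ref{lem:end} and~\ref{lem:sum}. We obtain
\[
\sH\le C(1+\sI+\sV+\eps\sH)\le C_\eps\big(\sI+\log(2+L)\big)+C\eps\sH .
\]
Choosing $\eps$ with $C\eps\le\frac12$ proves \eqref{eq:loglog}. By approximation it also holds for $F\ge0$.

We remove $L$ by the truncation method of \cite{BCLS}. Let $F$ be smooth and cylindrical with $\mu(F^2)=1$. Fix a smooth $\chi:\R\to[0,1]$ which is $0$ on $[-1,1]$ and $1$ outside $(-2,2)$. For $j\ge0$ put $F_j=2^j\chi(2^{-j}F)$ and $a_j=\mu(F_j^2)$. Then $\sum_j\cE(F_j)\le C\cE(F)$ and $\sum_ja_j\le2$.

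Since $\mu(F_j\ne0)\le4^{-j}$, Jensen's inequality gives $\Ent(F_j^2)\ge ja_j$. If $a_j\ge4^{-j}$, then \eqref{eq:loglog} applies to $F_j/\sqrt{a_j}$ with $L=3j$. As $C\log(2+3j)\le j/2+C'$, in every case we have
\[
ja_j\le C\cE(F_j)+Ca_j+j4^{-j}.
\]
Finally $a_j\ge4^j\mu(|F|\ge2^{j+1})$, so $\Ent(F^2)\le C+C\sum_jja_j\le C+C\cE(F)$. This extends to $\mathcal D(\cE)$ by Fatou's lemma. \qed

\section{Loop measures concentrated near long curves}\label{sec:nec}

\begin{theorem}\label{thm:nec}
Suppose that some averaged Jacobi operator $\cJ$ is negative semidefinite. Then there are $F_j\in\mathcal D(\cE)$ with $\mu(F_j^2)=1$ such that
\[
\Ent(F_j^2)\to\infty,\qquad\cE(F_j)/\Ent(F_j^2)\to0.
\]
In particular \eqref{DLSI} fails.
\end{theorem}

We make Brownian motion follow the curve of Lemma~\ref{lem:curve}, at an entropy cost of order $r^2$. A strong pull towards this fixed curve would cost too much energy. We pull instead towards a moving average of the past displacement. Fast fluctuations are then suppressed, while slow ones feel only a weaker force, which is tuned to balance the averaged curvature.

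Let $e$ and $\ov R$ be associated with $\cJ$, and let $\ov\Ric$ be the Ricci contraction of $\ov R$. There are three parameters, $\delta\in(0,\frac12)$, $\omega\ge1$ and $r$. We put
\[
a=(\delta^2\Id-\cJ)^{1/2},\qquad T=1-\delta^2,\qquad k=\omega^2,\qquad\Lambda=\omega r,
\]
so that $\delta\,\Id\le a\le C\,\Id$. Constants $C$ do not depend on the parameters, while $C_\delta$ may depend on $\delta$. Both may depend on the exponent of an $L^q$ norm. The symbol $o(1)$ refers to $r\to\infty$ with $\delta$ and $\omega$ fixed, and is uniform in time.

\subsection{Construction of the measure}
Let $y(u,z)\in\R^n$ be a smooth function on $\cP\times M$ which equals $u^{-1}\exp_x^{-1}z$ when $z$ is near the base point $x$ of $u$. For a frame $U$ at $z$ put $Y=y(u,z)$ and $K=d_zy\circ U$. When $z$ is near $x$, also put $N=U^{-1}/\!/u\in\operatorname{O}(n)$, where $/\!/$ is parallel transport along the short geodesic from $x$ to $z$. Let $H'_\xi$ act on $u$ and $H_\xi$ on $U$. For $z$ near $x$ and $|\xi|\le1$,
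\begin{equation}\label{eq:normal}
K=N^\top+O(|Y|^2),\qquad H'_\xi Y=-\xi+O(|Y|^2),\qquad\nabla_z^2y=O(|Y|),
\end{equation}
\begin{equation}\label{eq:frame}
\begin{aligned}
H'_\xi N&=-\tfrac12NR_u(\xi,Y)+O(|Y|^2),\\
H_\xi N&=-\tfrac12NR_u(N^\top\xi,Y)+O(|Y|^2).
\end{aligned}
\end{equation}
The formulas \eqref{eq:normal} are the usual expansions in normal coordinates. For \eqref{eq:frame}, the variation of $N$ is $-N\int_0^1R(j_s,Y)\,ds$, where the curvature and the Jacobi field $j$ are read in the frame transported from $u$. Up to $O(|Y|^2)$, the field $j_s$ equals $(1-s)\xi$ in the first case and $sN^\top\xi$ in the second. The remainders are smooth and $R_u$ is antisymmetric, so one more differentiation gives $H_\xi^2N=O(|Y|)$.

Take $\beta$ and $u_t$ from Lemma~\ref{lem:curve}, and let $Y_t,K_t,N_t$ be the values at $(u_t,U_t)$. For $t\le T$ define
\[
\theta_t=k\Lambda\int_0^te^{-k(\omega+a)(t-s)}Y_s\,ds,\qquad\Pi_t=r\beta_t-\Lambda Y_t+\omega\theta_t,\qquad v_t=K_t^\top\Pi_t,
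\]
and put
\[
\rho=\exp\Big(\int_0^T\la v,db\ra-\frac12\int_0^T|v|^2dt\Big),\qquad\nu=\rho\,\PP .
\]
Since $|\theta_t|\le r\sup_{s\le t}|Y_s|$, the drift $v$ is bounded. So $\nu$ is a probability measure, under which $W=b-\int v\,dt$ is a Brownian motion on $[0,T]$. From now on $\E$ and $\|\cdot\|_q$ refer to $\nu$.

\begin{lemma}\label{lem:grad}
The function $\log\rho$ is bounded and belongs to $\mathcal D(\cE)$. For $h\in\HH$,
\begin{equation}\label{eq:grad}
D_h\log\rho=\int_0^T\la\dot h+\tfrac12\Ric h,v\ra dt+\int_0^T\la\mathcal A_th,dW_t\ra,
\end{equation}
where, with the Hessians read in the frame $U_t$,
\[
\mathcal A_th=\sum_i\Pi^i_t\,\nabla_z^2y^i\,h_t-\Lambda K_t^\top\Big(K_th_t-k\omega\int_0^te^{-k(\omega+a)(t-s)}K_sh_s\,ds\Big).
\]
\end{lemma}

\begin{proof}
Let $S_t(z,\theta)=\la r\beta_t+\omega\theta,y(u_t,z)\ra-\frac\Lambda2|y(u_t,z)|^2$ and $f_t(z,\theta)=k\Lambda y(u_t,z)-k(\omega+a)\theta$. Then $v=U^{-1}\nabla S$ and $\dot\theta=f$. By It\^o's formula,
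\[
\log\rho=S_T(\gamma_T,\theta_T)-\int_0^TV_t(\gamma_t,\theta_t)\,dt,
\]
where $V=\partial_tS+\la f,\partial_\theta S\ra+\frac12\Delta S+\frac12|\nabla S|^2$. Replace the time integrals here and in $\theta$ by Riemann sums. The resulting cylindrical functions converge boundedly, together with their gradients. So $\log\rho\in\mathcal D(\cE)$, and $D_h\log\rho$ is given by the chain rule, with $D_hY=Kh$.

Now apply It\^o's formula to $D_hS=\la v,h\ra+\la\partial_\theta S,D_h\theta\ra$. Using the identity $\Delta\nabla S=\nabla\Delta S+\Ric\nabla S$, we get
\[
d(D_hS)=\big(D_hV+\la\dot h+\tfrac12\Ric h,v\ra\big)dt+\la\nabla^2S\,h+\partial_\theta\nabla S\,D_h\theta,dW\ra .
\]
The integrand of the last term is $\mathcal A_th$, which proves \eqref{eq:grad}.
\end{proof}

\subsection{Averaging of the parallel frame}
Let $\st$ be the first time at which the distance from $\gamma_t$ to the base point of $u_t$ reaches $r^{-1/3}$. We freeze $N$ at time $\st$, so that it is defined and orthogonal on all of $[0,T]$. Then $\wt W=\int N^\top dW$ is a Brownian motion. Put $\ov\Gamma=\ov R(e,\cdot)$. On an enlarged probability space consider the model
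\begin{equation}\label{eq:model}
d\theta^*=k\,d\wt W-ka\theta^*dt,\qquad dN^*=-N^*\ov\Gamma(\theta^*)\,dt,\qquad N^*_0=\Id,
\end{equation}
where $\theta_0^*$ is an independent centered Gaussian vector with covariance $\frac k2a^{-1}$. Thus $\theta^*$ is a stationary Ornstein--Uhlenbeck process and $N^*$ is orthogonal. The law of the model does not depend on $r$.

\begin{lemma}\label{lem:apriori}
The probability $\nu(\st\le T)$ decays faster than any power of $r$. For $q\ge2$ and large $r$,
\[
\|Y_t\|_q\le C\Lambda^{-1/2},\qquad\|\theta_t-\theta^*_t\|_q\le C_\delta(\omega e^{-k\delta t}+\omega^{-1}),\qquad\|\theta_t\|_q\le C_\delta\,\omega .
\]
\end{lemma}

\begin{proof}
Before $\st$ we have $|\Pi|\le r+2\omega r^{2/3}\le2r$ for large $r$. It\^o's formula and \eqref{eq:normal} give
\begin{equation}\label{eq:Y}
dY=dX-(\Lambda Y-\omega\theta)\,dt,\qquad dX=K\,dW+\iota\,dt,
\end{equation}
where $|\iota|\le C(|Y|+r|Y|^2)\le Cr^{1/3}$ before $\st$. So $\hat\theta=\theta+kY$ satisfies
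\begin{equation}\label{eq:theta}
d\hat\theta=k\,dX-ka\hat\theta\,dt+k^2aY\,dt .
\end{equation}
For fixed $\delta$ and $\omega$, it follows that $\sup_{t\le\st\wedge T}|\theta_t|$ is $O(r^{1/3})$ in every $L^q$. By \eqref{eq:Y}, uniformly for $t\le\st\wedge T$, the vector $Y_t$ then differs from $\int_0^te^{-\Lambda(t-s)}K\,dW$ by $O(r^{-2/3})$ in every $L^q$.

By the Burkholder--Davis--Gundy inequality, the supremum of this stochastic integral over any time interval of length $1/\Lambda$ has $L^q$ norm at most $C\Lambda^{-1/2}$. A union bound gives $\nu(\st\le T)=O(r^{1-q/6})$ for every $q$, and the bound on $Y_t$ follows.

After $\st$, the term $\iota$ is still bounded by a power of $r$. Therefore $\|\iota_t\|_q\le C/\omega+o(1)$, and likewise $\|K_t-N_t^\top\|_q=o(1)$. Subtracting \eqref{eq:model} from \eqref{eq:theta} gives
\[
\hat\theta_t-\theta_t^*=-e^{-kat}\theta_0^*+k\int_0^te^{-ka(t-s)}\big((K-N^\top)dW+\iota\,ds+kaY\,ds\big).
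\]
Since $\|\theta^*_t\|_q\le C_\delta\,\omega$, the other two bounds follow.
\end{proof}

All the remainder coefficients below are bounded by powers of $r$ after $\st$. As in the last proof, the event $\{\st\le T\}$ contributes $o(1)$ to their norms.

\begin{lemma}\label{lem:avg}
For $s\le t\le T$ we have
\begin{align}
\|N_t-N_s\|_2&\le C_\delta\big((t-s)^{1/2}+\omega(t-s)\big)+o(1),\label{eq:mod}\\
\|N_t-N_t^*\|_2&\le C_\delta\,\omega^{-1}+o(1),\label{eq:close}\\
\Big\|\int_0^tN_s(\Ric_{u_s}-\ov\Ric)\,ds\Big\|_2&=o(1).\label{eq:ricavg}
\end{align}
\end{lemma}

\begin{proof}
Put $\Gamma_t=R_{u_t}(\beta_t,\cdot)$. We apply It\^o's formula to $N$, using \eqref{eq:frame}. The term $-\Lambda Y$ in $\Pi$ does not contribute to leading order, because $R_u(Y,Y)=0$. So before $\st$,
\begin{equation}\label{eq:N}
dN=-rN\Gamma(Y)\,dt+O(|Y|)\,dW+O\big(|Y|+\omega|\theta||Y|+r|Y|^2\big)dt .
\end{equation}
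Introduce the bounded deterministic corrector $\wt\Gamma_t=\Lambda\int_t^1e^{-\Lambda(s-t)}\Gamma_s\,ds$, whose derivative is $\Lambda(\wt\Gamma-\Gamma)$. By \eqref{eq:Y},
\[
\omega^{-1}d\big(\wt\Gamma(Y)\big)=-r\Gamma(Y)\,dt+\wt\Gamma(\theta)\,dt+\omega^{-1}\wt\Gamma(dX).
\]
Let $\wt N=N(\Id-\omega^{-1}\wt\Gamma(Y))$, so that $\|\wt N_t-N_t\|_q=o(1)$. In the product rule for $\wt N$ the two terms $rN\Gamma(Y)\,dt$ cancel. What remains is $-N\wt\Gamma(\theta)\,dt-\omega^{-1}N\wt\Gamma(dX)$, together with remainders of the same size as those in \eqref{eq:N}. By Lemma~\ref{lem:apriori},
\begin{equation}\label{eq:Nt}
d\wt N=-N\wt\Gamma(\theta)\,dt+\mathfrak a\,dW+\mathfrak b\,dt,\qquad\|\mathfrak a_t\|_2+\|\mathfrak b_t\|_2\le C\omega^{-1}+o(1).
\end{equation}
This proves \eqref{eq:mod}.

Next, $d(N^{*\top})=\ov\Gamma(\theta^*)N^{*\top}dt$, and $\int_0^T\|\theta-\theta^*\|_2\,dt\le C_\delta/\omega$. Hence \eqref{eq:Nt} gives
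\begin{equation}\label{eq:compare}
\Big\|\wt N_tN_t^{*\top}-\Id-\int_0^tN_s(\ov\Gamma-\wt\Gamma_s)(\theta^*_s)N_s^{*\top}ds\Big\|_2\le C_\delta\,\omega^{-1}+o(1).
\end{equation}
We have $\int_0^t(\wt\Gamma-\Gamma)\,ds=O(\Lambda^{-1})$, so $\int_0^t(\ov\Gamma-\wt\Gamma)\,ds=o(1)$ by \eqref{eq:curve}. In the integral in \eqref{eq:compare}, freeze $N$, $\theta^*$ and $N^*$ on the intervals of a fixed partition. The frozen integral is $o(1)$ in $L^2$. By \eqref{eq:mod} and the boundedness of $N$, the upper limit of the freezing error as $r\to\infty$ tends to zero with the mesh. So the integral is $o(1)$, and \eqref{eq:close} follows. The same freezing argument proves \eqref{eq:ricavg}.
\end{proof}

The next lemma contains the cancellation for which $a$ was chosen.

\begin{lemma}\label{lem:cancel}
The process
\[
G^*_t=N^*_te-e-\frac12\int_0^tN^*\,\ov\Ric\,e\,ds+\int_0^tN^*a\,d\wt W
\]
satisfies $\|G_t^*\|_2\le\sqrt n\,\delta+C_\delta\,k^{-1/6}$ for $t\le T$.
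\end{lemma}

\begin{proof}
We omit the stars. By \eqref{eq:model},
\[
d(Ne)=N\cJ\theta\,dt=N(\delta^2-a^2)\theta\,dt,\qquad a\,d\wt W=a^2\theta\,dt+k^{-1}a\,d\theta .
\]
Integrating $Na\,d\theta$ by parts, we obtain
\begin{equation}\label{eq:G}
G_t=k^{-1}(N_ta\theta_t-a\theta_0)+\int_0^tN\varphi(k^{-1/2}\theta)\,ds+\delta^2\int_0^tN\theta\,ds,
\end{equation}
where $\varphi(x)=\ov R(e,x)ax-\frac12\ov\Ric\,e$. The first term has norm at most $C_\delta k^{-1/2}$.

The vector $k^{-1/2}\theta_s$ has covariance $\frac12a^{-1}$, and $\ov\Ric\,e=\sum_i\ov R(e,e_i)e_i$. So $\varphi(k^{-1/2}\theta_s)$ is centered. The process $\theta$ has spectral gap at least $k\delta$. Hence the integral of $\varphi(k^{-1/2}\theta)$ over an interval of length $\ell$ has norm at most $C_\delta(\ell/k)^{1/2}$. On such an interval $N$ varies by at most $C_\delta\ell k^{1/2}$ in $L^4$. The second term of \eqref{eq:G} therefore has norm at most $C_\delta((k\ell)^{-1/2}+\ell k^{1/2})$, and we choose $\ell=k^{-2/3}$.

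For the third term put $\widehat W_s=\wt W_s-2\int_0^sa\theta\,ds'$. Since $N$ is continuously differentiable, we have pathwise
\[
2\int_0^tN\theta\,ds=\int_0^tN_sa^{-1}d\wt W_s-N_t\int_0^tN_t^{-1}N_s\,a^{-1}d\widehat W_s .
\]
By reversibility, $s\mapsto\widehat W_{t-s}-\widehat W_t$ is the Brownian motion driving $s\mapsto\theta_{t-s}$. The orthogonal matrix $N_t^{-1}N_{t-s}$ is adapted to this reversed process. By It\^o's isometry each integral on the right has norm at most $(\tr a^{-2})^{1/2}\le\sqrt n/\delta$. So the third term of \eqref{eq:G} has norm at most $\sqrt n\,\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nec}}
We measure a random linear functional $\mathcal L$ on $\HH$ by the norm $(\sum_j\E\,\mathcal L(h^j)^2)^{1/2}$, where $(h^j)$ is an orthonormal basis. For $\mathcal L(h)=\int\la\mathcal C_th,dW\ra$ with adapted operators $\mathcal C_t:\HH\to\R^n$, the square of this norm is at most $n\,\E\int\|\mathcal C_t\|_{\mathrm{op}}^2\,dt$.

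We first simplify $\mathcal A_t$. After division by $r$, its first term is $o(1)$ by \eqref{eq:normal}. Extend $K_sh_s$ by zero to $s<0$. The second term, divided by $r$, equals
\[
-K_t^\top\omega a(\omega+a)^{-1}K_th_t+k\omega^2K_t^\top\int_{-\infty}^te^{-k(\omega+a)(t-s)}(K_sh_s-K_th_t)\,ds .
\]
Here $|\omega a(\omega+a)^{-1}-a|\le C/\omega$. If $|h|_\HH\le1$, then $|h_t|\le1$ and $|h_t-h_s|\le(t-s)^{1/2}$. So by \eqref{eq:mod}, the operator norm of the integral term is bounded in $L^2$ by
\[
C_\delta\,\omega\big((k\omega)^{-1/2}+k^{-1}\big)+o(1)\le C_\delta\,\omega^{-1/2}+o(1).
\]
Thus $r^{-1}\mathcal A_th=-N_taN_t^\top h_t$, up to an operator of this size.

By Lemma~\ref{lem:apriori} and \eqref{eq:curve}, we have $r^{-1}v=Ne+o(1)$ in $L^2(dt\otimes\nu)$. Also $\Ric_{U_t}=N_t\Ric_{u_t}N_t^\top+O(|Y_t|)$ before $\st$. We insert these facts in \eqref{eq:grad}, and then apply \eqref{eq:ricavg} and \eqref{eq:close}. Up to a functional of norm at most $C_\delta\,\omega^{-1/2}+o(1)$, the quantity $r^{-1}D_h\log\rho$ equals
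\begin{align*}
&\int_0^T\la\dot h,N^*e\ra dt+\frac12\int_0^T\la h,N^*\,\ov\Ric\,e\ra dt-\int_0^T\la h,N^*a\,d\wt W\ra\\
&\qquad=\int_0^T\la\dot h,G^*\ra dt+\la h_T,N^*_Te-G^*_T\ra .
\end{align*}
Since $h_1=0$, we have $|h_T|\le\delta|h|_\HH$. Lemma~\ref{lem:cancel} now gives
\begin{equation}\label{eq:small}
r^{-1}\big(\E|D\log\rho|_\HH^2\big)^{1/2}\le C\delta+C_\delta\,\omega^{-1/3}+o(1).
\end{equation}

Define $F>0$ by $F^2=\rho\,p_1(o,o)/p_{1-T}(\gamma_T,o)$. Then $F\in\mathcal D(\cE)$, and $F^2\mu=\nu$ on $\cF_T$ by \eqref{eq:bridge}. In particular $\mu(F^2)=1$. Both $F$ and $|DF|_\HH$ are $\cF_T$-measurable. The function $\log F^2-\log\rho$ and its gradient are bounded by $C_\delta$. Hence
\[
\Ent(F^2)\ge\frac12\E\int_0^T|v|^2dt-C_\delta=r^2\Big(\frac T2+o(1)\Big),
\]
while \eqref{eq:small} gives
\[
\cE(F)=\frac14\E|D\log F^2|_\HH^2\le r^2\big(C\delta+C_\delta\,\omega^{-1/3}+o(1)\big)^2 .
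\]
Taking $\delta$ small, then $\omega$ large, and then $r$ large, we obtain the required sequence. \qed

\section{Examples}\label{sec:ex}

All manifolds below are closed and simply connected.

\subsection{Products and Ricci-flat manifolds}

\begin{proposition}\label{prop:scal}
The best constant in \eqref{LSI} for a Riemannian product is the maximum of the best constants of its factors. If $M$ satisfies \eqref{LSI}, then every de Rham factor of $M$ has positive total scalar curvature.
\end{proposition}

\begin{remark}
So \eqref{LSI} fails for all Ricci-flat metrics, including those on K3 surfaces and on Calabi--Yau, $G_2$ and $\operatorname{Spin}(7)$ manifolds. These have no negatively curved region of the kind used in \cite{Eb}.
\end{remark}

\begin{proof}
On a product the loop measure is a product measure, and $|DF|_\HH^2$ is the sum of the squared gradients in the factors. One inequality between the constants is the tensorization of entropy \cite{Gr75}. The other follows by composing functions with the projection onto a factor.

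It remains to consider an irreducible $M$ with nonpositive total scalar curvature. Let $\lambda$ be the normalized measure on $\cP$ built from Riemannian volume and Haar measure on the fibers. It is preserved by all the fields $H_e$ and by the holonomy group. The tensor $\ov R$ is therefore holonomy invariant, and it takes values in the holonomy algebra. By Cartan's construction, see \cite{Si}, it is the curvature tensor of a simply connected symmetric space.

By irreducibility $\ov\Ric$ is a multiple of the identity, and its trace is the mean scalar curvature of $M$. So the symmetric space has no factor of compact type, and its sectional curvature is nonpositive. Thus $\cJ\le0$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Manifolds with generic holonomy}

\begin{proposition}\label{prop:generic}
Suppose that
\begin{equation}\label{eq:meanric}
\int_{SM}\Ric(\xi,\xi)\,\sigma(d\xi)>0
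\end{equation}
for every invariant probability measure $\sigma$ of the geodesic flow on the unit tangent bundle $SM$. Then \eqref{LSI} holds. If the holonomy group is $\operatorname{SO}(n)$, the converse is also true.
\end{proposition}

\begin{proof}
The projection $u\mapsto ue$ from $\cP$ to $SM$ intertwines the flow of $H_e$ with the geodesic flow. If $\sigma$ is the image of $\lambda$, then $\tr\cJ$ is the integral in \eqref{eq:meanric}. This proves the first claim.

Now suppose that the holonomy group is transitive on the unit sphere. The projection is then a principal bundle whose group is the stabilizer of $e$, and this group commutes with the flow. Any invariant $\sigma$ lifts, by Haar measure on the fibers, to an invariant $\lambda$ for which $\cJ$ commutes with the stabilizer. For $\operatorname{SO}(n)$ this forces $\cJ$ to be scalar on $e^\perp$. As $\cJ e=0$, it has a positive eigenvalue only if its trace is positive.
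\end{proof}

\begin{example}[Berger spheres]
Multiply the length of the Hopf fibers of the unit sphere $S^3$ by $t>0$. The holonomy group is $\operatorname{SO}(3)$. The Ricci eigenvalues are $2t^2$ in the vertical direction and $4-2t^2$ in the horizontal ones, and geodesics that start horizontally stay horizontal. Hence \eqref{LSI} holds if and only if $t<\sqrt2$.
\end{example}

\subsection{K\"ahler manifolds}
Let $\mathrm i$ be the complex structure, and let $\operatorname{Hsc}(\xi)$ be the holomorphic sectional curvature in the direction $\xi\in SM$.

\begin{proposition}\label{prop:kahler}
A K\"ahler manifold with $\operatorname{Hsc}>0$ satisfies \eqref{LSI}. If the holonomy group is $\operatorname{U}(n/2)$ with $n\ge4$, then \eqref{LSI} holds if and only if
\[
\max\Big\{\int\operatorname{Hsc}(\xi)\,\sigma(d\xi),\ \int\big(\Ric(\xi,\xi)-\operatorname{Hsc}(\xi)\big)\,\sigma(d\xi)\Big\}>0
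\]
for every invariant probability measure $\sigma$ of the geodesic flow.
\end{proposition}

\begin{proof}
The complex structure has the same matrix in all frames of $\cP$. If $\sigma$ is the image of $\lambda$, the two integrals are $\la\cJ\,\mathrm ie,\mathrm ie\ra$ and the trace of $\cJ$ over $\{e,\mathrm ie\}^\perp$. Positivity of either one gives a positive eigenvalue. Conversely, lift $\sigma$ as in the previous proof. Then $\cJ$ commutes with $\operatorname{U}(n/2-1)$ and annihilates $e$. So $\mathrm ie$ is an eigenvector and $\cJ$ is scalar on $\{e,\mathrm ie\}^\perp$. If both integrals are nonpositive, then $\cJ\le0$.
\end{proof}

\begin{corollary}
There is a closed four-manifold on which the set of metrics satisfying \eqref{LSI} is not open in the $C^\infty$ topology.
\end{corollary}

\begin{proof}
Hitchin \cite{Hi} constructed K\"ahler metrics with $\operatorname{Hsc}>0$ on every Hirzebruch surface $\mathbb F_l$. They are invariant under $\operatorname{SU}(2)$ and under rotation of the fibers, and they satisfy \eqref{LSI} by Proposition~\ref{prop:kahler}. Take $l=3$. The section $E$ with self-intersection $-3$ is a component of the fixed set of the rotations, so it is totally geodesic. By symmetry $E$ is round and $\Ric(\xi,\xi)$ is constant on its unit tangent vectors. This constant is negative, since $c_1\cdot E=-1$. So a great circle of $E$ violates \eqref{eq:meanric}.

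Perturb the metric near a point off $E$ so that the curvature operator at that point changes by a small multiple of the identity and is invertible. The holonomy group is then $\operatorname{SO}(4)$, and the metric near the great circle is unchanged. By Proposition~\ref{prop:generic}, \eqref{LSI} fails for the perturbed metric.
\end{proof}

\end{document}
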